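\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Infinite inverse cascade and slow energy decay \\
for plane Navier-Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ be a spatially almost periodic Navier-Stokes flow in $\mathbb R^2$
without external force, and assume that its initial spectrum stays away from
the origin, so that the Stokes flow decays exponentially.
We ask whether the Reynolds number of $u$ can nevertheless tend to infinity,
as the theory and the simulation of decaying plane turbulence suggest.
We prove that it can.
For every $\varepsilon>0$ we give an explicit, bounded and band-limited
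initial velocity whose flow passes energy to infinitely many larger scales.
Its Reynolds number grows at least like $t^{1/4-\varepsilon}$,
and its mean energy is bounded below by a multiple of
$t^{-1/2-\varepsilon}$ along a sequence of times.
In particular, the critical norm $\dot B^{-1}_{\infty,\infty}$
of this smooth solution blows up in infinite time.
\end{abstract}

\section{Introduction}
\label{intro}

We study the large time behavior of a viscous incompressible fluid which fills
the plane and is not at rest at space infinity.
With viscosity equal to one, the velocity $u$ and the pressure $p$ obey
\begin{equation}
\partial_tu+u\cdot\nabla u=\Delta u-\nabla p,\qquad \mbox{div $u$}=0,
\qquad u(\cdot,0)=u_0
\label{NS}
\end{equation}
in $\mathbb R^2\times(0,\infty)$.
Our flows are almost periodic in $x$ and of the form
$u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$, where $\psi$ has mean zero.
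Writing $\langle\cdot\rangle$ for the mean value over the plane, we consider
\begin{equation}
e(t)=\langle|u(t)|^2\rangle,\qquad R(t)=\langle\psi(t)^2\rangle^{1/2}.
\label{eR}
\end{equation}
The first quantity is the mean energy.
The second is a velocity times a length, divided by the viscosity,
and we take it as the Reynolds number of the flow.

For flows of finite energy the viscosity always prevails in the end.
The energy tends to zero by Kato \cite{Ka} and Masuda \cite{Ma}.
By Schonbek \cite{S} and Wiegner \cite{W}, it inherits the algebraic decay of the
Stokes flow $e^{t\Delta}u_0$ up to a limiting rate, however large $u_0$ is.
A different picture is expected for spatially homogeneous flows.
In the theory of Batchelor \cite{Ba}, the eddies of decaying plane turbulence
grow for ever, and so does the Reynolds number.
Chasnov \cite{Ch} found numerically a critical initial Reynolds number.
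Below it the flow enters a viscous final period, at it the energy decays like
$t^{-1}$, and above it the Reynolds number increases with time.

The problem addressed here is whether \eqref{NS} has a solution of this last kind.
Of course, one must not supply the large eddies with the data: parallel flows solve the heat
equation, and they decay as slowly as one likes if the spectrum of $u_0$ reaches
the origin. We therefore ask the following question.
\begin{quote}
Suppose that $u_0$ is bounded and that its spectrum lies in an annulus.
Can the nonlinearity make $R(t)$ tend to infinity, and make $e(t)$ decay
more slowly than the critical rate $t^{-1}$?
\end{quote}

Bounded data give rise to a unique global solution, see Giga, Matsui and Sawada
\cite{GMS}, but little is known about its behavior as $t\to\infty$;
we refer to Gallay \cite{Ga} and to Gallay and Slijep\v cevi\'c \cite{GS}.
The answer to the question is negative for periodic flows, which decay
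exponentially. It is also negative for small data, by the theory of
Giga, Inui, Mahalov and Saal \cite{GIMS}, see Remark \ref{small}.

The results closest to ours concern inverse cascades on the torus.
Bourgain and Pavlovi\'c \cite{BP} produced a large slow mode from the beat of two
fast waves.
Palasek \cite{P} iterated such a transfer on $\mathbb T^3$ and observed that each
step squares the Reynolds number.
He obtained a family of solutions with bounded critical data and
arbitrarily large growth.
Each member of this family performs finitely many steps, and the separation of scales
is chosen after the number of steps.
Coiculescu and Palasek \cite{CP} and Cheskidov, Dai and Palasek \cite{CDP}
constructed cascades with infinitely many steps, the latter in all dimensions $d\geq2$.
These come down from infinite frequency in finite time, with velocities of
critical size.
See also Cheskidov and Hou \cite{CH} for related cascades from data of infinite energy,
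and Nguyen \cite{N} for inverse transfer near a collapse of plane vortices.
We know of no earlier example of an unforced plane flow which
keeps a cascade going for all time with unbounded Reynolds number.

Our main result answers the question in the affirmative.
Given $\varepsilon>0$, we write down a band-limited $u_0$ for which
\begin{equation}
R(t)\geq c\,t^{1/4-\varepsilon}\quad(t\geq1),\qquad
e(t_k)\geq c\,t_k^{-1/2-\varepsilon}\quad(t_k\to\infty).
\label{result-intro}
\end{equation}
By mixing finitely many such flows we also obtain a homogeneous and isotropic
random flow whose mean energy lies between multiples of $t^{-1/2-\varepsilon}$ and
$t^{-1/2}$ for all $t\geq1$.
We do not reach the full scenario of Batchelor, in which the mean energy has a positive limit.
The energy of our flows does tend to zero, and whether this is so for all plane flows
remains open.

The mechanism is the beat of \cite{BP} combined with the repeated squaring of \cite{P}.
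At the $k$-th step the flow is close to a shear wave of wave number $\lambda_k$
with a slowly modulated amplitude.
While viscosity destroys this wave, its Reynolds stress creates a new one of wave number
$\lambda_{k+1}=\lambda_k^2$, turned by $45$ degrees, which carries the remaining modulations.
Two difficulties arise from the infinite number of steps.

First, a shear wave of large Reynolds number is violently unstable, and an error committed
at one step is exposed to the instabilities of all later steps.
Thus we cannot perturb around an approximate solution in a standard norm.
We use instead a Wiener algebra whose weight measures each digit of the frequency in the
scale $(\lambda_k)$ and gives every digit its own shrinking radius of analyticity.
Shrinking radii are a classical device, used for slowly varying data by
Chemin, Gallagher and Paicu \cite{CGP}.
With infinitely many of them, our large datum becomes small,
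and a single contraction argument controls the flow for all time.

Second, the modulation which creates the $j$-th wave is far weaker than the errors of the
first step, and yet we must show that it survives $j$ steps.
We do so by additional weights which detect whether a frequency involves the $j$-th scale.

Section \ref{result} contains the statements.
The weighted estimate is proved in section \ref{global}.
In section \ref{transfer} we deduce from it a recursion which
leads from one wave to the next.
Section \ref{growth} solves this recursion and concludes the proofs.

\section{Main results}
\label{result}

All functions below are absolutely convergent series
$f(x)=\sum_{\xi}\widehat f(\xi)e^{i\xi\cdot x}$ over a countable subgroup of $\mathbb R^2$.
We put
\[
\|f\|=\sum_\xi|\widehat f(\xi)|,\qquad
f_A=\sum_{\xi\in A}\widehat f(\xi)e^{i\xi\cdot x},
\]
and recall that $\|f\|_\infty\leq\|f\|$ and
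$\langle|f|^2\rangle=\sum|\widehat f(\xi)|^2$.
We write $\xi\times\xi'=\xi_1\xi_2'-\xi_2\xi_1'$, and $\Re$ denotes the real part.
By the solution of \eqref{NS} we mean the unique mild solution which is bounded on
finite time intervals \cite{GMS}. It is smooth, and $e(t)$ is nonincreasing because
$e'(t)=-2\langle|\nabla u|^2\rangle$.

For $k\geq0$ and $j\geq1$ let
\[
n_k=\begin{cases}(1,0),&k\mbox{ even},\\ (1,1),&k\mbox{ odd},\end{cases}
\qquad
\sigma_k=2^{-k-20},\qquad s_0=1,\qquad s_j=\sigma_1\cdots\sigma_j .
\]
Given $\varepsilon>0$ and a large integer $\Lambda$, our initial velocity is
$u_0=\nabla^\perp\psi_0$ with
\begin{equation}
\psi_0(x)=2c_*\Lambda^{(1-\varepsilon)/2}\sum_{j=0}^\infty s_j\cos(\eta_j\cdot x),
\qquad
\eta_j=\sum_{k=0}^j\Lambda^{1-2^k}n_k .
\label{data}
\end{equation}
Here $c_*>0$ is an absolute constant, which is fixed in section \ref{global}.
Since $1\leq|\eta_j|\leq1+2/\Lambda$, the field $u_0$ is entire, all its derivatives are
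bounded, and $\|e^{t\Delta}u_0\|_\infty\leq\|u_0\|e^{-t}$.

\begin{theorem}
Let $0<\varepsilon\leq1/5$. There is a constant $\Lambda_0=\Lambda_0(\varepsilon)$ such that,
for every integer $\Lambda\geq\Lambda_0$, the solution $u=\nabla^\perp\psi$ of \eqref{NS}
with the datum \eqref{data} satisfies $\|u(t)\|+\|\psi(t)\|<\infty$ for all $t\geq0$
and has the following properties.
\begin{enumerate}
\item
For all $t\geq1$,
\begin{equation}
R(t)\geq\sup_\xi|\widehat\psi(\xi,t)|\geq\frac{1}{10}\,t^{1/4-\varepsilon}.
\label{reynolds}
\end{equation}
\item
At the times $t_k=\Lambda^{2^{k+1}-2}$, $k\geq1$, we have
\begin{equation}
e(t_k)\geq\frac{1}{100}\,t_k^{-1/2-\varepsilon}.
\label{slow}
\end{equation}
The fraction of $e(t_k)$ carried by the frequencies with
$\frac12t_k^{-1/2}\leq|\xi|\leq t_k^{-1/2+\varepsilon}$ tends to one as $k\to\infty$.
\item
There is a constant $C_\Lambda$ such that
$\|u(t)\|_\infty\leq C_\Lambda t^{-1/4}$ for all $t\geq1$.
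\end{enumerate}
\label{main}
\end{theorem}

The second assertion says that the energy really moves to larger and larger scales.
The third shows that the exponent in \eqref{slow} is optimal for this flow,
up to $\varepsilon$.

\begin{remark}
Large data are necessary. If $\|\psi_0\|<1$, then \eqref{stream} and \eqref{mu} below give
\[
\frac{d}{dt}\|\psi\|+\|\Delta\psi\|\leq\|u\|^2\leq\|\psi\|\,\|\Delta\psi\| .
\]
Hence $R(t)\leq\|\psi_0\|$ and $\int_0^\infty e\,dt<\infty$, so that $e(t)=o(t^{-1})$.
This is the argument of Lei and Lin \cite{LL}; see also \cite{GIMS}.
Small multiples of \eqref{data} are therefore in the subcritical regime.
\label{small}
\end{remark}

\begin{remark}
The exponent $1/2$ comes from a restriction of our method.
During the life of one wave, the next wave must displace it by less than a wavelength.
We make no claim about slower decay, or about generic data.
\label{limit}
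\end{remark}

We use the norm
$\|f\|_{\dot B^{-1}_{\infty,\infty}}=\sup_{s>0}s^{1/2}\|e^{s\Delta}f\|_\infty$.

\begin{corollary}
Let $0<\varepsilon\leq1/5$.
\begin{enumerate}
\item
The flow of Theorem \ref{main} has a bounded initial stream function, so that
$u_0\in BMO^{-1}$, while
$\|u(t)\|_{\dot B^{-1}_{\infty,\infty}}\geq c\,t^{1/4-\varepsilon}$ for all $t\geq1$.
\item
There is a random smooth solution of \eqref{NS} with the following properties.
Its law is invariant under translations and rotations.
Its initial velocity is bounded by a deterministic constant and has spectrum in
$\{1\leq|\xi|\leq2\}$. For all $t\geq1$,
\[
c\,t^{-1/2-\varepsilon}\leq\mathbb E|u(x,t)|^2\leq Ct^{-1/2}.
\]
\end{enumerate}
\label{cor}
\end{corollary}

\section{Global estimate of the flow}
\label{global}

Set
\[
\delta=\varepsilon/10\leq1/50,\qquad a=1/2+5\delta .
\]
Until the proof of Theorem \ref{main}, the letter $C$ denotes absolute constants.
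We take $\Lambda$ large, depending only on $\delta$, whenever this is needed.
Define
\[
\lambda_k=\Lambda^{-2^k}\quad(k\geq-1),\qquad
\zeta_k=\lambda_kn_k,\quad U_k=2^{-k}\lambda_k^a,\quad M_k=U_k/\lambda_k\quad(k\geq0).
\]
The numbers $U_k$ and $M_k$ will bound the velocity and the stream function of the $k$-th wave.
Note that
\begin{equation}
\lambda_{k+1}=\lambda_k^2,\qquad M_k^2=2^{1-k}M_{k+1},\qquad M_{k+1}\geq2M_k,
\qquad 2^{-k}\geq\lambda_k^\delta .
\label{scales}
\end{equation}
Let $\Gamma_k$ be the group generated by $\zeta_0,\dots,\zeta_k$, and let
$\Gamma=\bigcup_k\Gamma_k$. Nonzero elements of $\Gamma_k$ have length at least $\lambda_k/2$.

It is convenient to dilate \eqref{data} by the factor $\Lambda$.
Until the proof of Theorem \ref{main}, we thus denote by $u=\nabla^\perp\psi$ the flow with
\begin{equation}
\psi_0=2c_*M_0\sum_{j\geq0}s_j\cos(\eta_{0,j}\cdot x),
\qquad \eta_{k,j}:=\zeta_k+\dots+\zeta_j .
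\label{data2}
\end{equation}

We begin with the digits of a frequency.
Write $\xi=\alpha_k(\xi)n_k+\alpha_{k+1}(\xi)n_{k+1}$, where the linear form $\alpha_k$ depends
only on the parity of $k$. For every $k$ we have $|\alpha_k(\xi)|\leq2|\xi|$ and
\begin{equation}
\begin{split}
&|\xi|\leq2|\alpha_k(\xi)|+2|\alpha_{k+1}(\xi)|,\\
&|\xi'\times\xi''|\leq2|\xi'||\alpha_k(\xi'')|+2|\xi''||\alpha_k(\xi')| .
\end{split}
\label{coord}
\end{equation}
Put
\[
[\xi]_l=\frac{|\alpha_l(\xi)|}{\lambda_l}\quad(l=0,1),\qquad
[\xi]_l=\frac{\mbox{dist}\,(\alpha_l(\xi),\lambda_{l-2}\mathbb Z)}{\lambda_l}\quad(l\geq2).
\]
Each $[\cdot]_l$ is subadditive and vanishes on $\Gamma_j$ for $j<l$.
Moreover $[\eta_{0,j}]_l\leq2$ for all $j$ and $l$, and
\begin{equation}
|\alpha_l(\xi)|=\lambda_l[\xi]_l\qquad\mbox{if $l\leq1$ or $|\xi|\leq\lambda_{l-2}/4$}.
\label{digit}
\end{equation}

Next we describe the velocity which is allowed at frequency $\xi\neq0$ and time $t$.
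Let $\vartheta(s)=(1+s/4)^{-2}$ and $\vartheta_k(t)=\vartheta(\lambda_k^2t)$, and set
\[
V(r)=\max_{k\geq0}\,U_k\min\{1,r/\lambda_k\}^5,\qquad
E(\xi,t)=V(|\xi|)\,\vartheta(|\xi|^2t).
\]
The function $V$ is nondecreasing, and $V(2r)\leq32V(r)$.
We have $\min\{1,r/\lambda_k\}^4\vartheta(r^2t)\leq\vartheta_k(t)$.
Therefore, if the maximum in $V(|\xi|)$ is attained at $k$, then
\begin{equation}
E(\xi,t)\leq U_k\min\{1,|\xi|/\lambda_k\}\,\vartheta_k(t).
\label{E-bound}
\end{equation}

The radius $\rho_l$ attached to the $l$-th digit, and the rate $h_l$ at which it shrinks, are
\[
h_l(t)=\frac{1}{M_l}\sum_{0\leq k<l}U_k^2\,\vartheta_k(t),\qquad
\rho_l(t)=2^{-l}+\int_t^\infty h_l(s)\,ds .
\]
Since $\int_0^\infty\vartheta_k\,dt=4\lambda_k^{-2}$, it follows from \eqref{scales} that
$2^{-l}\leq\rho_l(t)\leq33\cdot2^{-l}$.
Viscosity and the shrinking of the radii together provide the damping
\[
d(\xi,t)=|\xi|^2+\sum_{l\geq0}h_l(t)[\xi]_l .
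\]
The following inequality is the heart of the matter. We omit the variable $t$.

\begin{lemma}
Let $\xi',\xi''$ and $\xi=\xi'+\xi''$ be nonzero elements of $\Gamma$ with
$|\xi'|\leq|\xi''|$. Then
\begin{equation}
\frac{|\xi'\times\xi''|}{|\xi'|}\cdot\frac{E(\xi')E(\xi'')}{E(\xi)}
\leq C\big(d(\xi')+d(\xi'')\big)
\label{symbol}
\end{equation}
for all $t\geq0$.
\label{lem-symbol}
\end{lemma}

\begin{proof}
Put $b=|\xi'\times\xi''|/|\xi'|$, so that $b\leq|\xi''|$ and $b\leq|\xi|$.
Let the maximum in $V(|\xi'|)$ be attained at $k$.
Since $|\xi|\leq2|\xi''|$, we have $\vartheta(|\xi''|^2t)\leq16\,\vartheta(|\xi|^2t)$.
Thus it suffices to estimate $bE(\xi')V(|\xi''|)/V(|\xi|)$.
If $|\xi|\geq|\xi''|/2$, then $V(|\xi''|)\leq32V(|\xi|)$.
If $|\xi|<|\xi''|/2$, then $|\xi''|\leq2|\xi'|$, and so
\begin{equation}
V(|\xi''|)\leq32V(|\xi'|)\leq32U_k .
\label{V2}
\end{equation}

Suppose first that $|\xi|\geq\min\{|\xi''|/2,\lambda_k/8\}$.
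By the preceding remarks $V(|\xi''|)\leq CV(|\xi|)$, and only $bE(\xi')$ remains to be estimated.
When $|\xi''|\geq\lambda_{k-1}/4=\lambda_k^{1/2}/4$, the viscosity is enough, because $a>1/2$ gives
\[
bE(\xi')\leq U_k|\xi''|\leq4|\xi''|^2 .
\]
When $|\xi''|<\lambda_{k-1}/4$, we may apply \eqref{digit} with $l=k+1$ to both
$\xi'$ and $\xi''$. By \eqref{coord} and \eqref{E-bound},
\begin{equation*}
\begin{split}
bE(\xi')&\leq\frac{U_k\vartheta_k}{\lambda_k}\,\lambda_{k-1}\lambda_{k+1}
\big([\xi']_{k+1}+[\xi'']_{k+1}\big)\\
&\leq2^{-k}\lambda_k^2\vartheta_k\big([\xi']_{k+1}+[\xi'']_{k+1}\big).
\end{split}
\end{equation*}
This proves \eqref{symbol}, since
$h_{k+1}\geq U_k^2\vartheta_k/M_{k+1}=2^{1-k}\lambda_k^2\vartheta_k$.

Suppose now that $|\xi|<\min\{|\xi''|/2,\lambda_k/8\}$.
Choose $i\geq k+1$ with $\lambda_i/8\leq|\xi|<\lambda_{i-1}/8$.
Then $V(|\xi|)\geq8^{-5}U_i$, and \eqref{digit} applies to $\xi$ with $l=i$ and $l=i+1$.
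From \eqref{coord}, \eqref{E-bound} and \eqref{V2} we get
\begin{equation*}
\begin{split}
\frac{bE(\xi')V(|\xi''|)}{V(|\xi|)}
\leq C\,\frac{|\xi|}{U_i}\,U_k^2\vartheta_k
&\leq CU_k^2\vartheta_k\Big(\frac{[\xi]_i}{M_i}+\frac{[\xi]_{i+1}}{M_{i+1}}\Big)\\
&\leq C\big(h_i[\xi]_i+h_{i+1}[\xi]_{i+1}\big).
\end{split}
\end{equation*}
The subadditivity of the digits now yields \eqref{symbol}.
\end{proof}

To follow the individual scales we need extra weights $v:\Gamma\to[1,\infty)$.
We call $v$ admissible if $v\equiv1$ or if $v=v_j$ for some $j\geq1$, where
\[
v_j(\xi)=\begin{cases}
1,&\xi\in\Gamma_{j-1},\\
1/s_j,&\xi\in\Gamma_{j-1}\pm\zeta_j,\\
1/(s_j\sigma_j),&\mbox{otherwise}.
\end{cases}
\]
Since $s_j\leq\sigma_j$, admissible weights satisfy $v(\xi'+\xi'')\leq v(\xi')v(\xi'')$.
Hence $\|f\|_v=\sum v|\widehat f|$ is an algebra norm.
Let
\[
w(\xi,t)=\frac{v(\xi)}{E(\xi,t)}\exp\Big(\sum_{l\geq0}\rho_l(t)[\xi]_l\Big).
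\]
We denote by $X_v$ the Banach space of real solenoidal fields with frequencies in
$\Gamma\setminus\{0\}$, continuous Fourier coefficients and finite norm
\[
\|u\|_{X_v}=\sum_{\xi\neq0}\Big(\sup_{t\geq0}\,w|\widehat u|
+\int_0^\infty d\,w|\widehat u|\,dt\Big).
\]

\begin{proposition}
There is an absolute constant $c_*>0$ such that the solution with the datum \eqref{data2}
satisfies $\|u\|_{X_v}\leq1$ for every admissible $v$.
\label{prop-global}
\end{proposition}

\begin{proof}
We have $\partial_t\log w\leq|\xi|^2/2-\sum_lh_l[\xi]_l$.
So, if $\partial_tf-\Delta f=g$, then $z=w|\widehat f|$ satisfies
$\partial_tz+\frac12dz\leq w|\widehat g|$. It follows that
\begin{equation}
\|f\|_{X_v}\leq3\sum_{\xi\neq0}\Big(w(\xi,0)|\widehat f(\xi,0)|
+\int_0^\infty w|\widehat g|\,dt\Big).
\label{linear}
\end{equation}
Let $f,\widetilde f\in X_v$ and let $g$ be the Helmholtz projection of
$f\cdot\nabla\widetilde f$. Because $\widehat f(\xi')\cdot\xi'=0$, we have $\widehat g(0)=0$ and
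\[
|\widehat g(\xi)|\leq\sum_{\xi'+\xi''=\xi}
\frac{|\xi'\times\xi''|}{\min\{|\xi'|,|\xi''|\}}\,
|\widehat f(\xi')|\,|\widehat{\widetilde f}(\xi'')| .
\]
The product $wE$ is submultiplicative in $\xi$. Therefore Lemma \ref{lem-symbol} gives
\begin{equation}
\sum_{\xi\neq0}\int_0^\infty w|\widehat g|\,dt\leq C\|f\|_{X_v}\|\widetilde f\|_{X_v}.
\label{bilinear}
\end{equation}

For the datum we have $|\widehat u_0(\pm\eta_{0,i})|\leq2c_*U_0s_i$ and
$E(\eta_{0,i},0)=U_0$, and the exponent in $w(\pm\eta_{0,i},0)$ is at most $132$.
For $v=v_j$,
\[
\sum_{i\geq0}s_iv(\eta_{0,i})\leq\sum_{i<j}s_i+1+\sum_{i>j}\frac{s_i}{s_j\sigma_j}\leq4,
\]
and the same bound holds for $v\equiv1$. Hence
$\sum w(\xi,0)|\widehat u_0(\xi)|\leq Cc_*$.

If $c_*$ is a small absolute constant, then \eqref{linear} and \eqref{bilinear} show that the
Picard iteration for \eqref{NS} converges in the unit ball of $X_v$.
The iterates do not depend on $v$.
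Since $w\geq1/U_0$, the limit is a bounded mild solution, and so it is the solution of \eqref{NS}.
\end{proof}

The exponential weight confines the flow to thin bands.
We divide $\Gamma\setminus\{0\}$ into the shells
\[
S_0=\{|\xi|\geq\lambda_0/8\},\qquad
S_k=\{\lambda_k/8\leq|\xi|<\lambda_{k-1}/8\}\quad(k\geq1).
\]
Let $A_k$ be the set of $\xi\in\Gamma$ for which there is an integer $m$ with
\[
|\xi-m\zeta_k|\leq\lambda_k^{2-\delta},\qquad 1\leq|m|\leq\lambda_k^{-\delta}.
\]
This integer is unique and is denoted by $m(\xi)$.
On $A_k$ we have $\lambda_k/2\leq|\xi|\leq2\lambda_k^{1-\delta}$. In particular $A_k\subset S_k$.
Note that $\eta_{k,j}\in A_k$ for all $j\geq k$.

\begin{lemma}
For every admissible $v$, all $k\geq0$ and all $t\geq0$,
\begin{equation}
\|u_{A_k}(t)\|_v\leq CU_k\vartheta_k(t),\qquad
\|u_{S_k\setminus A_k}(t)\|_v\leq C\lambda_k^{10}\vartheta_k(t).
\label{bands}
\end{equation}
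Consequently $\|u_{S_k}\|_v\leq CU_k\vartheta_k$,
$\sum_{i\geq k}\|u_{S_i}\|_v\leq CU_k$ and $\|\psi_{A_k}\|_v\leq CM_k\vartheta_k$.
\label{lem-bands}
\end{lemma}

\begin{proof}
On $S_k$ we have $\vartheta(|\xi|^2t)\leq C\vartheta_k(t)$.
If $\xi\in A_k$ and $i<k$, then
$U_i(|\xi|/\lambda_i)^5\leq32\lambda_k^{5/2-5\delta}\leq U_k$. So $V(|\xi|)\leq U_k$ on $A_k$,
and the first estimate follows from Proposition \ref{prop-global}.

Let $\xi\in S_k$ and assume that $[\xi]_k$, $[\xi]_{k+1}$ and $[\xi]_{k+2}$ are all at most
$\lambda_k^{-\delta}/4$. Let $m$ be an integer nearest to $\alpha_k(\xi)/\lambda_k$.
By \eqref{digit} and the definition of $[\xi]_{k+2}$,
\[
|m|\leq\lambda_k^{-\delta},\qquad
|\xi-m\zeta_k|\leq2\lambda_{k+2}[\xi]_{k+2}+2\lambda_{k+1}[\xi]_{k+1}\leq\lambda_k^{2-\delta}.
\]
Also $m\neq0$, as $|\xi|\geq\lambda_k/8$. Thus $\xi\in A_k$.
This shows that $\sum_l\rho_l[\xi]_l\geq2^{-k-4}\lambda_k^{-\delta}$ on $S_k\setminus A_k$.
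Since $V\leq1$ and $\exp(-2^{-k-4}\lambda_k^{-\delta})\leq\lambda_k^{10}$,
the second estimate follows.
\end{proof}

\section{Transfer from one scale to the next}
\label{transfer}

Throughout this section $v$ is an arbitrary admissible weight.
The vorticity equation shows that, for $\xi\neq0$,
\begin{equation}
\partial_t\widehat\psi(\xi)+|\xi|^2\widehat\psi(\xi)
=\sum_{\xi'+\xi''=\xi}\mu(\xi',\xi'')\widehat\psi(\xi')\widehat\psi(\xi''),
\label{stream}
\end{equation}
where
\begin{equation}
\mu(\xi',\xi'')=\frac{(\xi'\times\xi)(\xi\cdot\xi'')}{|\xi|^2},\qquad
|\mu|\leq|\xi'||\xi''|,\qquad|\mu|\leq\frac{|\xi'\times\xi''||\xi''|}{|\xi|}.
\label{mu}
\end{equation}
In particular $\|\psi(t)\|\leq\|\psi_0\|+\int_0^t\|u\|^2ds<\infty$.

We split the restriction of the right-hand side of \eqref{stream} to $A_k$ as $F_k+N_k$.
Here $F_k$ collects the pairs with $\xi',\xi''\in A_{k-1}$, and $F_0=0$.
By \eqref{mu} and \eqref{bands},
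\begin{equation}
\|F_k(t)\|_v\leq CU_{k-1}^2\vartheta_{k-1}(t)^2\qquad(k\geq1).
\label{F}
\end{equation}
All the other interactions are negligible.

\begin{lemma}
For every $k\geq0$ we have $\int_0^\infty\|N_k\|_v\,dt\leq C\lambda_k^{10\delta}M_k$.
\label{lem-rest}
\end{lemma}

\begin{proof}
For a pair $(\xi',\xi'')$ with sum in $A_k$, let $i$ be the smaller of the indices of the two
shells containing $\xi'$ and $\xi''$.
One of the two frequencies has length at least $\lambda_k/4$, so $i\leq k$.
Except in the last case below, we use
$|\mu\,\widehat\psi(\xi')\widehat\psi(\xi'')|\leq|\widehat u(\xi')||\widehat u(\xi'')|$
together with Lemma \ref{lem-bands}.

The pairs with $i\leq k-2$ contribute at most
\[
C\sum_{i\leq k-2}\int_0^\infty U_i^2\vartheta_i\,dt\leq CM_{k-2}^2\leq CM_{k-1}
\leq C\lambda_k^{(1-a)/2}M_k,
\]
and $(1-a)/2\geq1/5\geq10\delta$.

The pairs with $i\in\{k-1,k\}$ which have a member in $S_i\setminus A_i$ contribute at most
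$C\sum_i\lambda_i^8\leq C$. This is enough, because $\lambda_k^{10\delta}M_k\geq1$.
Every remaining pair has a member in $A_i$.
If $i=k-1$, the other member has length at least
$\lambda_{k-1}/2-2\lambda_k^{1-\delta}\geq\lambda_{k-1}/8$. It then lies in $S_{k-1}$, hence in
$A_{k-1}$, and the pair belongs to $F_k$.

So let $i=k$. If the other member lies in a shell of larger index, the contribution is at most
\[
C\int_0^\infty U_k\vartheta_kU_{k+1}\,dt\leq C\lambda_k^{2a-1}M_k=C\lambda_k^{10\delta}M_k .
\]
Finally, if both members lie in $A_k$, then $|\xi'\times\xi''|\leq C\lambda_k^{3-2\delta}$
and $|\xi''|/|\xi|\leq C\lambda_k^{-\delta}$.
By the last bound in \eqref{mu}, the contribution is at most
\[
C\lambda_k^{3-3\delta}\int_0^\infty M_k^2\vartheta_k^2\,dt\leq C\lambda_k^{a-3\delta}M_k
\leq C\lambda_k^{10\delta}M_k . \qedhere
\]
\end{proof}

The forcing $F_k$ acts during a time which is short compared with the life of the $k$-th wave.
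It therefore plays the role of an initial value. We define
\[
\Psi_0=\psi_0,\qquad\Psi_k=\int_0^\infty F_k\,dt\quad(k\geq1).
\]
These are real functions with spectrum in $A_k$.
We have $\|\Psi_k\|_v\leq CM_k$, by \eqref{F} and \eqref{scales} for $k\geq1$
and directly for $k=0$.
Let $H_k(t)$ be the function with coefficients
$e^{-m(\xi)^2|\zeta_k|^2t}\,\widehat\Psi_k(\xi)$, so that
$\|H_k(t)\|_v\leq CM_k\vartheta_k(t)$. Put $\tau_k=\lambda_k^{-3/2}$.

\begin{lemma}
We have
\begin{equation}
\|\psi_{A_k}(t)-H_k(t)\|_v\leq C\lambda_k^{10\delta}M_k\qquad(t\geq\tau_k,\ k\geq0),
\label{late}
\end{equation}
\begin{equation}
\Big\|\psi_{A_k}(t)-\int_0^tF_k\,ds\Big\|_v\leq C\lambda_k^{10\delta}M_k
\qquad(t\leq\tau_k,\ k\geq1).
\label{early}
\end{equation}
\label{lem-profile}
\end{lemma}

\begin{proof}
The spectrum of $\psi_0$ lies in $A_0$.
We write the Duhamel formula for \eqref{stream} on $A_k$ and discard $N_k$ by Lemma \ref{lem-rest}.
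For $\xi\in A_k$ we have
\[
\tau_k|\xi|^2\leq4\lambda_k^{1/2-2\delta}\leq4\lambda_k^{10\delta},
\]
while \eqref{F} gives $\int_0^\infty\|F_k\|_v\,ds\leq CM_k$. This proves \eqref{early}.

For $s\leq\tau_k\leq t$, the same two bounds allow us to replace $e^{-(t-s)|\xi|^2}$ by
$e^{-t|\xi|^2}$. By \eqref{F} and $\tau_k\lambda_{k-1}^2=\lambda_k^{-1/2}$, the later times
contribute only
\[
\int_{\tau_k}^\infty\|F_k\|_v\,ds\leq C\lambda_k^{3/2}M_k .
\]
Finally, $|\xi|^2=m(\xi)^2|\zeta_k|^2(1+O(\lambda_k^{1-\delta}))$ on $A_k$.
Hence $e^{-t|\xi|^2}$ and $e^{-m(\xi)^2|\zeta_k|^2t}$ differ by at most
$C\lambda_k^{1-\delta}$, uniformly in $t$. This proves \eqref{late}.
\end{proof}

We now show that $\Psi_{k+1}$ is, up to a small error, a fixed multiple of the slow part of
$\Psi_k^2$.

\begin{proposition}
Let $\kappa_k=(-1)^{k+1}/4$. For all $k\geq0$ and $0\leq t\leq\infty$,
\begin{equation}
\Big\|\int_0^tF_{k+1}\,ds-\kappa_k\big(\Psi_k^2-H_k(t)^2\big)_{A_{k+1}}\Big\|_v
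\leq C\lambda_k^{8\delta}M_k^2 .
\label{recursion-t}
\end{equation}
In particular,
\begin{equation}
\Psi_{k+1}=\kappa_k(\Psi_k^2)_{A_{k+1}}+Z_k,\qquad
\|Z_k\|_v\leq C\lambda_k^{8\delta}M_k^2 .
\label{recursion}
\end{equation}
\label{prop-recursion}
\end{proposition}

\begin{proof}
Let $\xi',\xi''\in A_k$ and $\xi=\xi'+\xi''\in A_{k+1}$.
Since $|\xi|<\lambda_k/2$, we must have $m(\xi')=-m(\xi'')=:m$.
Up to relative errors $O(\lambda_k^{1-\delta})$, the vectors $\xi'$, $\xi''$ and $\xi/|\xi|$ equal
$m\zeta_k$, $-m\zeta_k$ and $\pm n_{k+1}/|n_{k+1}|$.
The angle from $n_k$ to $n_{k+1}$ is $(-1)^k\pi/4$. Hence \eqref{mu} gives
\[
\mu(\xi',\xi'')=2\kappa_km^2|\zeta_k|^2\big(1+O(\lambda_k^{1-\delta})\big),
\qquad|\mu|\leq C\lambda_k^{2-2\delta}.
\]
Replace in $F_{k+1}$ the symbol $\mu$ by $2\kappa_km^2|\zeta_k|^2$ and the function $\psi_{A_k}$ by
$H_k$. The time integral then equals
$\kappa_k(\Psi_k^2-H_k(t)^2)_{A_{k+1}}$, because
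\[
\int_0^t2m^2|\zeta_k|^2e^{-2m^2|\zeta_k|^2s}ds=1-e^{-2m^2|\zeta_k|^2t}.
\]
Recall that $\psi_{A_k}$ and $H_k$ are bounded by $CM_k\vartheta_k$ in the norm $\|\cdot\|_v$.
So the first replacement costs at most $C\lambda_k^{1-3\delta}M_k^2$.
The second costs at most $C\lambda_k^{2-2\delta}\tau_kM_k^2$ on $[0,\tau_k]$ and,
by \eqref{late}, at most
\[
C\lambda_k^{2-2\delta}\,\lambda_k^{10\delta}M_k^2\int_0^\infty\vartheta_k\,ds
\leq C\lambda_k^{8\delta}M_k^2
\]
on $[\tau_k,\infty)$. Since $1/2-2\delta\geq8\delta$, this proves \eqref{recursion-t}.
\end{proof}

\section{Growth of the Reynolds number}
\label{growth}

It remains to show that the recursion \eqref{recursion} does not degenerate.
For $j\geq1$, let $Q_j$ delete the frequencies in $\Gamma_{j-1}$, and let $Q_j'$ delete those in
$\Gamma_{j-1}+\{0,\zeta_j,-\zeta_j\}$. Then
\begin{equation}
\|Q_j(f^2)\|\leq2\|f\|\|Q_jf\|,\qquad
\|Q_j'(f^2)\|\leq2\|f\|\|Q_j'f\|+\|Q_jf\|^2 .
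\label{product}
\end{equation}
Taking $v=v_j$ in \eqref{recursion}, we obtain
\begin{equation}
\|Q_jZ_k\|\leq C\lambda_k^{8\delta}M_k^2s_j,\qquad
\|Q_j'Z_k\|\leq C\lambda_k^{8\delta}M_k^2s_j\sigma_j .
\label{Z}
\end{equation}
Thus the errors which involve the $j$-th scale carry the same small factor $s_j$ as the
modulation that we wish to follow.

We separate the main mode of the $k$-th wave by writing
\[
p_k=\widehat\Psi_k(\zeta_k),\qquad P_k=2\Re\big(p_ke^{i\zeta_k\cdot x}\big),\qquad
G_k=\Psi_k-P_k .
\]
Define also
\[
c_0=c_*M_0,\qquad c_{k+1}=2\kappa_k\overline{p_k}\,c_k,\qquad b_k=|c_k|s_k .
\]

\begin{proposition}
For every $k\geq0$ we have
\begin{equation}
b_k\geq\lambda_k^\delta M_k,\qquad|p_k-c_ks_k|\leq b_k/100,\qquad\|G_k\|\leq20\sigma_kb_k .
\label{main-mode}
\end{equation}
Moreover, for all $j\geq\max\{k,1\}$,
\begin{equation}
\big\|Q_j\Psi_k-2\Re\big(c_ks_je^{i\eta_{k,j}\cdot x}\big)\big\|\leq\theta_k|c_k|s_j,
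\label{ind1}
\end{equation}
\begin{equation}
\|Q_j'\Psi_k\|\leq\theta_{k,j}'|c_k|s_j\sigma_j,
\label{ind2}
\end{equation}
with $\theta_k\leq1/100$ and $\theta_{k,j}'\leq20$.
\label{prop-lower}
\end{proposition}

\begin{proof}
We assume that $\Lambda^\delta\geq2^{24}/c_*$.
For $k=0$ all assertions follow from \eqref{data2}, with $p_0=c_0$, $\theta_0=4\sigma_1$ and
$\theta_{0,j}'=4$. Suppose that they hold up to some $k\geq0$.
Then $|p_k|\geq0.99\,b_k$ and
\[
g_k:=\|G_k\|/|p_k|\leq21\sigma_k .
\]

We first estimate $b_{k+1}$. Since $|c_{k+1}|=|p_k||c_k|/2$, we have
$b_{k+1}\geq\sigma_{k+1}b_k^2/4$.
By \eqref{scales}, the ratios $x_i=b_i/M_i$ therefore satisfy $x_0=c_*$ and
$x_{i+1}\geq2^{-2i-22}x_i^2$ for $i\leq k$.
As $\sum_{i\geq0}(2i+22)2^{-i-1}=24$, we conclude that
\[
x_{k+1}\geq(2^{-24}c_*)^{2^{k+1}}\geq\lambda_{k+1}^\delta .
\]
This is the first assertion of \eqref{main-mode} for $k+1$.
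It also gives $|c_{k+1}|\geq b_{k+1}\geq\lambda_k^{2\delta}M_k^2/2$.
Hence \eqref{Z} becomes
\begin{equation}
\|Q_jZ_k\|\leq z_k|c_{k+1}|s_j,\qquad\|Q_j'Z_k\|\leq z_k|c_{k+1}|s_j\sigma_j,
\qquad z_k:=C\lambda_k^{6\delta}.
\label{Z2}
\end{equation}

Now let $j\geq k+1$, and let $Q$ stand for $Q_j$ or $Q_j'$.
The spectrum of $P_k$ lies in $\Gamma_{j-1}$.
So $Q$ commutes with multiplication by $P_k$, and $QG_k=Q\Psi_k$.
Since $(P_k^2)_{A_{k+1}}=0$, we deduce from \eqref{recursion} that
\begin{equation}
Q\Psi_{k+1}=2\kappa_k(P_k\,Q\Psi_k)_{A_{k+1}}+\kappa_kQ(G_k^2)_{A_{k+1}}+QZ_k .
\label{step}
\end{equation}
For a given $\xi\in A_k$, at most one of the frequencies $\xi\pm\zeta_k$ belongs to $A_{k+1}$.
Thus, for $f$ with spectrum in $A_k$,
\[
\|2\kappa_k(P_kf)_{A_{k+1}}\|\leq\frac{|p_k|}{2}\|f\|=\frac{|c_{k+1}|}{|c_k|}\|f\| .
\]
The same operator maps $2\Re(c_ks_je^{i\eta_{k,j}\cdot x})$ to
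$2\Re(c_{k+1}s_je^{i\eta_{k+1,j}\cdot x})$.
In other words, the first term of \eqref{step} amplifies the errors no more than the signal.

We estimate the second term of \eqref{step} by \eqref{product}, using
$\|Q_jG_k\|\leq(2+\theta_k)|c_k|s_j$, and the third by \eqref{Z2}.
We obtain \eqref{ind1} and \eqref{ind2} for $k+1$, with
\[
\theta_{k+1}=\theta_k+(2+\theta_k)g_k+z_k,\qquad
\theta_{k+1,j}'=(1+g_k)\theta_{k,j}'+\frac{3s_{j-1}}{s_k}+z_k .
\]
Here the term $3s_{j-1}/s_k$ comes from
\[
\frac{|\kappa_k|\,\|Q_jG_k\|^2}{|c_{k+1}|s_j\sigma_j}
\leq\frac{(2+\theta_k)^2|c_k|s_{j-1}}{2|p_k|}\leq\frac{3s_{j-1}}{s_k}.
\]
We have $\sum_{i\leq k}g_i\leq21\cdot2^{-19}$ and $\sum_{i\leq j-1}s_{j-1}/s_i\leq2$,
while $\sum_iz_i\leq10^{-3}$ for large $\Lambda$.
Therefore $\theta_{k+1}\leq1/100$ and $\theta_{k+1,j}'\leq20$.

Finally we take $j=k+1$. Nonzero elements of $\Gamma_k$ have length at least $\lambda_k/2$.
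Hence $A_{k+1}$ does not meet $\Gamma_k$, and it meets $\Gamma_k\pm\zeta_{k+1}$ only at
$\pm\zeta_{k+1}$. This means that
\[
Q_{k+1}\Psi_{k+1}=\Psi_{k+1},\qquad Q_{k+1}'\Psi_{k+1}=G_{k+1}.
\]
The last two assertions of \eqref{main-mode} for $k+1$ thus follow from \eqref{ind1} and \eqref{ind2}.
\end{proof}

Each wave is established before its predecessor has died out, as the next lemma shows.

\begin{lemma}
Let $k\geq1$ and $\lambda_{k-1}^{-2}\leq t\leq\lambda_k^{-2}$. Then
\begin{equation}
|\widehat\psi(\zeta_k,t)|\geq\frac{b_k}{10}\geq\frac{1}{10}\,\lambda_k^{-1/2+7\delta}.
\label{mode}
\end{equation}
\label{lem-mode}
\end{lemma}

\begin{proof}
The second inequality follows from \eqref{main-mode} and \eqref{scales}.
If $t\geq\tau_k$, we use \eqref{late} and $|\zeta_k|^2t\leq2$ to get
\[
|\widehat\psi(\zeta_k,t)|\geq e^{-2}|p_k|-C\lambda_k^{10\delta}M_k
\geq(0.13-C\lambda_k^{9\delta})b_k .
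\]
If $t\leq\tau_k$, we combine \eqref{early} with \eqref{recursion-t}, applied at $t$ and at $\infty$.
Since $\lambda_{k-1}^{8\delta}M_{k-1}^2\leq2\lambda_k^{4\delta}M_k$, we find
\[
\big|\widehat\psi(\zeta_k,t)-p_k\big|
\leq\frac14\big|\widehat{H_{k-1}(t)^2}(\zeta_k)\big|+C\lambda_k^{3\delta}b_k .
\]
Any two frequencies with sum $\zeta_k$ include one outside $\Gamma_{k-1}$.
Every coefficient of $\Psi_{k-1}$ is bounded by $|p_{k-1}|$, and
$|\zeta_{k-1}|^2t\geq1$. By \eqref{ind1}, the first term on the right is therefore at most
\[
\frac14\,e^{-2}\cdot2|p_{k-1}|\,\|Q_k\Psi_{k-1}\|\leq2.01\,e^{-2}\,b_k\leq0.3\,b_k .
\]
In both cases \eqref{mode} holds for large $\Lambda$.
\end{proof}

\noindent
{\it Proof of Theorem \ref{main}}.
We first finish with the dilated flow \eqref{data2}.
Every $t\geq\Lambda^2$ lies in one of the intervals of Lemma \ref{lem-mode}.
There $\lambda_k^{-1}\geq t^{1/2}$, so that
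\[
\sup_\xi|\widehat\psi(\xi,t)|\geq\tfrac{1}{10}\,t^{1/4-7\delta/2}.
\]
At $t=\lambda_k^{-2}$ the same lemma gives
\begin{equation}
\langle|u(t)|^2\rangle\geq\lambda_k^2|\widehat\psi(\zeta_k,t)|^2
\geq\tfrac{1}{100}\,\lambda_k^{1+14\delta}=\tfrac{1}{100}\,t^{-1/2-7\delta}.
\label{energy}
\end{equation}
At this time Lemma \ref{lem-bands} yields
\[
\|u-u_{A_k}\|\leq C\sum_{i<k}U_i(\lambda_k/\lambda_i)^4+C\lambda_k^{10}+CU_{k+1}\leq C\lambda_k .
\]
So the frequencies outside $A_k$ carry at most the fraction $C\lambda_k^{1-14\delta}$ of the
energy \eqref{energy}.
Since $\vartheta(s)\leq Cs^{-a/2}$, Lemma \ref{lem-bands} also gives
\[
\|u(t)\|_\infty\leq C\sum_{k\geq0}U_k\vartheta_k(t)\leq Ct^{-a/2}\qquad(t>0).
\]

The flow with the datum \eqref{data} is $\Lambda u(\Lambda x,\Lambda^2t)$, and its stream function is
$\psi(\Lambda x,\Lambda^2t)$.
This scaling multiplies the frequencies by $\Lambda$ and turns the time $\lambda_k^{-2}$ into $t_k$.
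It maps $A_k$ into the set
$\{\frac12t_k^{-1/2}\leq|\xi|\leq t_k^{-1/2+\varepsilon}\}$ for large $k$.
Because $7\delta\leq\varepsilon\leq1/5$ and $a>1/2$, the estimates above imply all three assertions.
\hfill$\Box$
\bigskip

\noindent
{\it Proof of Corollary \ref{cor}}.
For $s=|\xi|^{-2}$ we have
\[
s^{1/2}\|e^{s\Delta}u\|_\infty\geq s^{1/2}e^{-1}|\widehat u(\xi)|=e^{-1}|\widehat\psi(\xi)| .
\]
Hence the first assertion follows from \eqref{reynolds}.

For the second assertion, let $m$ and $\Lambda$ be large and put
$\Lambda_i=\lceil\Lambda^{2^{i/m}}\rceil$ for $0\leq i<m$.
Let $u^{(i)}$ be the flow of Theorem \ref{main} with the parameters $\varepsilon/2$ and $\Lambda_i$,
and let $e_i$ be its mean energy.
We choose $i$ uniformly at random and multiply the Fourier coefficients of $u^{(i)}$ by a
Haar distributed character of its frequency group. We then apply a uniformly distributed rotation.
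These operations preserve \eqref{NS}.
The resulting law is invariant under translations and rotations, and
\[
\mathbb E|u(x,t)|^2=\frac1m\sum_{i=0}^{m-1}e_i(t).
\]
The upper bound follows from the third assertion of Theorem \ref{main}.

Arrange the times $\Lambda_i^{2^{k+1}-2}$, $0\leq i<m$, $k\geq1$, in increasing order.
If $m$ and $\Lambda$ are large, the ratio of the logarithms of consecutive times is eventually less
than $1+\varepsilon/2$.
So for every large $t$ there are $i$ and $k$ such that
$T=\Lambda_i^{2^{k+1}-2}$ lies in $[t,t^{1+\varepsilon/2}]$.
Since $e_i$ is nonincreasing, \eqref{slow} gives
\[
e_i(t)\geq e_i(T)\geq\tfrac{1}{100}\,t^{-(1+\varepsilon)(1+\varepsilon/2)/2}
\geq\tfrac{1}{100}\,t^{-1/2-\varepsilon}.
\]
By monotonicity, the lower bound extends to all $t\geq1$ with a smaller constant.
\hfill$\Box$

\end{document}
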